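\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cyc}{\operatorname{cyc}}

\title{Sampling Monotone Spin Systems on Sparse Random Graphs\\ at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial-time sampling and approximate counting algorithms on the Erd\H os--R\'enyi graph $\G(n,d/n)$ for every monotone spin system with soft interactions, for every $d>0$ and every value of the parameters. The same follows for the ferromagnetic Potts and random-cluster models, for all $q\ge2$, all $d$ and all temperatures. Galanis, Goldberg and Smolarova had obtained this for large $d$ and for $q$ exponentially large in $d$.

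The algorithm needs no description of the phases, and it works at first-order transitions and at critical points alike. It restrains the total magnetisation, solves the model on graphs of logarithmic size, and merges these into the input graph one edge at a time while running Glauber dynamics. Our main technical result is that the restrained dynamics mixes from a warm start whenever the prescribed magnetisation has nearly maximal free energy.
\end{abstract}

\section{Introduction}

At low temperature, a ferromagnetic Gibbs distribution can split into phases separated by exponentially narrow bottlenecks. Sampling is then \#BIS-hard on general graphs for many models, including the Potts model with $q>2$ \cite{GJ}. On random graphs one expects efficient algorithms nevertheless. The usual route has two steps: identify the phases, then show that each is stable enough to be sampled from a known starting point.

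On random regular graphs both steps rest on finite-dimensional calculations. On $\G(n,d/n)$ the phases correspond to solutions of a distributional fixed-point equation on Poisson trees, whose number and stability are not known in general. Galanis, Goldberg and Smolarova \cite{GGS} treated the random-cluster model on $\G(n,d/n)$ for large $d$ and $q\ge\exp(\Omega(d\log d))$, where each phase is a small perturbation of a ground state. We show that neither step is needed, and obtain an algorithm for all degrees and all temperatures.

We first define the models. For $q,\beta>0$, the \emph{random-cluster (RC) model} on $G=(V,E)$ gives $F\subseteq E$ the weight $q^{c(F)}(\e^\beta-1)^{|F|}$, where $c(F)$ counts the components of $(V,F)$. For integer $q$, colouring the components uniformly at random yields the $q$-state Potts model.

A \emph{monotone spin system} has spins $\{0,\dots,k\}$, positive vertex weights $\lambda$, and a symmetric positive matrix $A$ with
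\begin{equation}\label{eq:tp2}
A(a,b)A(a',b')>A(a,b')A(a',b)\qquad\text{whenever } a>a',\ b>b'.
\end{equation}
A configuration $x\in\{0,\dots,k\}^V$ has weight $w(x)=\prod_v\lambda(x_v)\prod_{ab\in E}A(x_a,x_b)$. Examples are the ferromagnetic two-spin systems with any external field, and the systems with $A(a,b)=\e^{\beta ab}$ and arbitrary $\lambda$, such as the Blume--Capel model. In both models $Z$ denotes the sum of the weights, and the Gibbs distribution is proportional to the weight.

Say that a model is \emph{tractable on $\G(n,d/n)$} if for every constant $a>0$ there is a randomised polynomial-time algorithm with the following property. With high probability (whp) over $G\sim\G(n,d/n)$, with probability at least $3/4$ the algorithm produces an estimate $\hat Z=(1\pm n^{-a})Z$ and a polynomial-time sampler within total variation distance $n^{-a}$ of the Gibbs distribution.

\begin{theorem}\label{thm:rc}
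For all reals $d>0$, $q\ge2$ and $\beta>0$, the RC model is tractable on $\G(n,d/n)$.
\end{theorem}

We deduce this from the following general result.

\begin{theorem}\label{thm:main}
For every $d>0$, every monotone spin system is tractable on $\G(n,d/n)$.
\end{theorem}

There are no exceptional parameter values. Theorem~\ref{thm:main} applies when several phases coexist, when the dominant phase cannot be reached from an extreme configuration, and at critical and multicritical points, where the dominant phase is only marginally stable.

The degree of the polynomial depends on $a$, $d$ and the model, so our bounds are not uniform as $\beta\to\infty$, unlike those of \cite{GGS}. We do not treat hard constraints, or the RC model with $1<q<2$.

\subsection{Discussion and Further Related Work}

On random regular graphs, Helmuth, Jenssen and Perkins \cite{HJP} gave all-temperature algorithms for the RC model with large $q$. Galanis and \v Stefankovi\v c \cite{GS} recently covered every $q>2$ and every degree, and \cite{BGPZ,Li} bound the worst-case mixing time at low temperature. On $\G(n,d/n)$, rapid mixing is known in the uniqueness regime \cite{BG}, and Chen et al.\ \cite{CGGMSZ} obtained faster low-temperature mixing for the Potts model through an analysis of Poisson trees. On general graphs, $q=2$ is tractable \cite{JS}, and Liu and Yin \cite{LY} treat all log-supermodular weights on $n$ Boolean variables in time $\exp(\widetilde O(n^{1/3}))$.

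The work closest in technique is \cite{GS}. There, a weak Poincar\'e inequality is derived from the fact that two samples from one phase disagree only on small components, and it is combined with annealing as in \cite{HMRW}. We use the same two-sample starting point. In our setting, however, the disagreements may percolate, and we have no planted model with which to describe them.

Several other ingredients come from earlier work. Fixing the magnetisation, or penalising it quadratically, removes bottlenecks on expanders in \cite{BBD,KOT,NP}. The two-replica cluster representation is that of Chayes, Machta and Redner \cite{CMR}. Our cluster estimates adapt the tree-graph bound of Aizenman and Newman \cite{AN} and the trifurcation count of Burton and Keane \cite{BK}. Splitting a random graph into two is the interpolation of \cite{GT,BGT}, which we use as an annealing schedule. The two-spin approximation of the RC model is due to Bencs, Borb\'enyi and Csikv\'ari \cite{BBC}.

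\subsection{Overview: annealing in the graph instead of the temperature}

Annealing in the temperature fails when it crosses a first-order transition. We keep all parameters fixed and change the graph. Redrawing the edges one at a time turns a random graph into two independent random graphs of half the size, with the same average degree. The free energy per vertex of a nearly optimal magnetisation barely changes along the way. Every relevant magnetisation is therefore already relevant on graphs of logarithmic size, which can be solved by enumeration.

It remains to show that Glauber dynamics keeps up. Near a critical point, small fluctuations of the graph may make the prescribed magnetisation slightly unstable. The disagreement clusters of two samples then percolate, and cannot be flipped one at a time.

We therefore hold back a small part $u$ of the coupling on each edge. Near-optimality forces the resulting clusters to be small. Their signs form an Ising model with couplings of order $u$, whose interaction matrix has top eigenvalue at most $1+o(1)$. The restraint removes a constant fraction of this eigenvalue, and this gives a spectral gap. Throughout, all we need to know about the graph is that, given the two samples, each edge is uniform up to a constant factor.

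\section{Proof Outline of Theorems~\ref{thm:rc} and~\ref{thm:main}}

Fix a monotone spin system and $d$. The constants $c,C>0$ may depend on them and may change from line to line, and $n$ is large.

\subsection{Ensembles and slices}

Let $\Hc(n,m)$ be the multigraph on $V=[n]$ with $m$ labelled edges, whose endpoints are independent and uniform. We always have $dn/4\le m\le dn$. Given its number of edges, $\G(n,d/n)$ with random edge labels and orientations is $\Hc(n,m)$ conditioned to be simple, an event of probability $\Omega(1)$. So it suffices to work with $\Hc(n,m)$.

More generally, an \emph{ensemble} assigns to each edge label $e$ a \emph{block} $B(e)$, and draws the endpoints of $e$ independently and uniformly from $B(e)$. The allowed blocks are $V$ and, for even $n$, its two halves $V_1,V_2$. The numbers of edges assigned to $V_1$ and to $V_2$ differ by at most one. If at least half of the edges are assigned to $V$, then $V$ is the only \emph{main block}. Otherwise the main blocks are $V_1$ and $V_2$. The main blocks partition $V$, and each has at least $m/5$ edges assigned to it.

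\begin{definition}[Slices]
Write $\bar x_B=|B|^{-1}\sum_{v\in B}x_v$. For $M\in[0,k]$, let
\[
w_M(x)=w(x)\exp\Big(-\sum_e(\bar x_{B(e)}-M)^2\Big),\qquad Z_M=\sum_xw_M(x),\qquad\mu_M=w_M/Z_M .
\]
The \emph{deficiency} of $M$ in the ensemble is $\delta(M)=\frac1n\E\log(Z/Z_M)\ge0$.
\end{definition}

Moving an edge, or changing its block, changes $\log w_M(x)$ by $O(1)$. In particular, Azuma's inequality applies to $\log(Z/Z_M)$.

\subsection{Mixing within a slice, and halving}

Let $\mathcal E(f)=\frac1n\sum_v\E\Var_v f$ be the Dirichlet form of heat-bath Glauber dynamics. A distribution satisfies the \emph{weak Poincar\'e inequality} $\mathrm{WPI}(\Lambda,\gamma)$ if
\[
\Var f\le\Lambda\,\mathcal E(f)+\gamma\|f\|_\infty^2\qquad\text{for all }f.
\]
Reweighting by a factor $\Theta(1)$ changes $\Lambda$ and $\gamma$ by constant factors. By tensorisation of variance, a product of such distributions, on $n$ vertices in total, satisfies $\mathrm{WPI}(n\Lambda,n\gamma)$.

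\begin{proposition}\label{prop:mix}
There are constants $\kappa,C$ such that the following holds. Let $\log n\le L\le\exp((\log n)^{2/5})$, and suppose that $\delta(M)\le L^{-\kappa}$ in some ensemble. With probability at least $1-\e^{-4L}$ over the graph:
\begin{enumerate}[(1)]
\item $\mu_M$ satisfies $\mathrm{WPI}(\e^{CL},\e^{-L})$;
\item $\Var_{\mu_M}(\sum_if_i)\le L^\kappa\sum_i\|f_i\|_\infty^2$ whenever each $f_i$ depends on at most two vertices and each vertex occurs in at most two of the $f_i$.
\end{enumerate}
\end{proposition}

The \emph{halving path} of $G\sim\Hc(n,m)$ is the following random sequence of graphs.
\begin{enumerate}[(1)]
\item If $n$ is odd, go through the edges in order and redraw inside $[n-1]$ those that meet vertex $n$. Then set this isolated vertex aside and drop it from the penalty. If $m$ is odd, delete the last edge.
\item Redraw the edges one at a time, alternately inside $V_1$ and inside $V_2$, and update their blocks.
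\end{enumerate}
The path ends with two independent copies of $\Hc(\lfloor n/2\rfloor,\lfloor m/2\rfloor)$, over which $w_M$ factorises. Each step changes $\log w_M$ by $O(1)$. Part (1) changes the deficiency by $O(1/n)$. Its intermediate graphs have density $O(1)$ with respect to $\Hc(n,m)$, so they inherit the conclusions of Proposition~\ref{prop:mix}.

\begin{proposition}\label{prop:halve}
There is $c>0$ such that, if $\delta(M)\le(\log n)^{-2\kappa}$ in $\Hc(n,m)$, then the deficiency of $M$ varies by at most $n^{-c}$ along the halving path.
\end{proposition}

Propositions~\ref{prop:mix} and~\ref{prop:halve} are proved in Sections~\ref{sec:mix} and~\ref{sec:halve}.

\subsection{Annealing and proof of Theorem~\ref{thm:main}}

We use annealed importance sampling \cite{Neal}. Let $w_0,\dots,w_T$ be weights with $|\log(w_{j+1}/w_j)|=O(1)$, with sums $Z_j$ and distributions $\mu_j$. Subdivide each step into $P$ equal steps of the logarithm, and call the resulting weights $\tilde w_l$. A \emph{run} draws $X_0\sim\mu_0$ and obtains $X_{l+1}$ from $X_l$ by a fixed number of Glauber steps for $\tilde w_{l+1}$. It returns the last state $X$ and
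\[
W=Z_0\prod_l\tilde w_{l+1}(X_l)/\tilde w_l(X_l).
\]
A \emph{reverse run} starts from $\mu_T$ and applies the same chains in the opposite order. By reversibility, every trajectory satisfies
\begin{equation}\label{eq:ais}
W\cdot\Pr\nolimits_{\rm forward}=Z_T\cdot\Pr\nolimits_{\rm reverse},\qquad\text{and hence}\qquad\E[W\one_{X=x}]=w_T(x).
\end{equation}
This identity needs no mixing assumption. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:ais}
Suppose that every $\mu_j$ satisfies $\mathrm{WPI}(\Lambda,\gamma)$ with $\gamma\le(\epsilon/T)^{30}$, where $T$ is large. Then there is a run with $\Lambda\cdot\mathrm{poly}(T/\epsilon)$ Glauber steps for which $X$ is within $\epsilon$ of $\mu_T$, and $W=(1\pm\epsilon)Z_T$ with probability at least $1-\epsilon$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\epsilon=n^{-a'}$ for a large constant $a'$. Among the numbers $\lfloor n/2^j\rfloor$, choose
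\[
N_0=\Theta(\log n),\qquad N_1=\Theta\big(\exp((\log\log n)^3)\big).
\]
Halve $G$ recursively until it consists of $r\le n/N_1$ pieces of size $N_1$ and some isolated vertices. Draw one more graph $G_*$ with the same distribution as these pieces. Turn each piece into a copy of $G_*$ by replacing its edges one at a time; all intermediate pieces again have that distribution. Call this sequence the \emph{upper path}. The \emph{lower path} halves $G_*$ recursively into pieces of size $N_0$. We run both paths backwards.

Let $M$ range over $\{0,\frac1n,\dots,k\}$, and call $M$ \emph{good} if $\delta(M)\le N_1^{-1/2}$ in $\Hc(n,m)$. The algorithm does not need to know which values are good. By Proposition~\ref{prop:halve} and induction, a good $M$ has deficiency at most $N_1^{-1/2}+O(N^{-c})$ in every piece of size $N\ge N_0$.

Apply Proposition~\ref{prop:mix} to each piece, with $L=C\log n$ for large $C$ on the upper path, and with $L=(\log\log n)^4$ on the lower path. Both choices are in the permitted range. On the lower path, changing $M$ by $1/N_1$ reweights by $\Theta(1)$, so the union bound is over only $N_1^{O(1)}$ events. Hence whp, for all good $M$, Lemma~\ref{lem:ais} applies with polynomial running time, with accuracy $\epsilon$ on the upper path and accuracy $1/10$ on the lower path. Now do the following for every $M$.

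\emph{The lower path.} Let $w_*,Z_*,\mu_*$ refer to slice $M$ on $G_*$. The pieces of size $N_0$ are solved by enumeration, so we can perform runs ending at $w_*$. Let $\theta$ be the median value of $W$ over $n$ runs. With probability $1-\e^{-\Omega(n)}$ we have $\Pr(W\ge\theta)\ge1/3$, and also $\theta\in[Z_*/2,2Z_*]$ if $M$ is good.

Accept a run with probability $\min(1,W/\theta)$. The acceptance probability $\alpha$ is at least $1/3$, and by \eqref{eq:ais} the accepted state has law at most $3w_*/\theta$. Apply polynomially many further Glauber steps and call the resulting law $\nu$. Then $\nu\le3w_*/\theta$ still holds.

Suppose that $M$ is good. The start is then at most $6\mu_*$, and $G_*$ lies on the upper path, so $\nu$ is within $\epsilon$ of $\mu_*$ (see \eqref{eq:warm}). By \eqref{eq:ais},
\[
\alpha\theta=Z_*\,\E_{\rm reverse}\min(\theta/W,1).
\]
Both $\alpha$ and the last expectation are means of $[0,1]$-valued variables and are at least $1/6$. Estimating them, with reverse runs started from $\nu$, gives $\hat Z_*=(1\pm O(\epsilon))Z_*$. For every $M$ we cap $\hat Z_*$ at $2\theta$, so that $\hat Z_*\nu\le6w_*$ whether or not $M$ is good.

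\emph{The upper path.} Perform a run that starts from $r$ independent samples of $\nu$ and uses $\hat Z_*$ in place of $Z_*$. Isolated vertices are treated exactly. Let $W_M$ be the returned weight. If $M$ is good, then $W_M=(1\pm O(n\epsilon))Z_M$ with probability $1-O(n\epsilon)$, and further runs sample $\mu_M$ with error $O(n\epsilon)$.

If $M$ is not good, \eqref{eq:ais} still gives $\E W_M\le6^rZ_M$. By Azuma's inequality, whp all such $M$ have $6^rZ_M\le Z\exp(-n/(2\sqrt{N_1}))$. Their true and estimated weights are therefore both negligible.

\emph{Combining the slices.} Choose $M$ with probability proportional to $W_M$ and sample from its slice. Up to error $n^{O(1)}\epsilon$, the result has law $w\phi/\sum_MZ_M$, where
\[
\phi(x)=\sum_M\e^{-m(\bar x_V-M)^2}\in[1,kn+1].
\]
Accepting $x$ with probability $1/\phi(x)$ gives the Gibbs distribution. The acceptance probability is $Z/\sum_MZ_M\ge1/(kn+1)$, and estimating it gives $Z$.
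\end{proof}

\subsection{The RC model and proof of Theorem~\ref{thm:rc}}

Let $\pi$ be the RC distribution, and let $\cyc(F)$ count the components of $(V,F)$ that contain a cycle. The following is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cyc}
$\E_{G\sim\Hc(n,m)}\E_{F\sim\pi}\,2^{\cyc(F)}\le n^{O(1)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
Put $y=\e^\beta-1$. Following \cite{BBC}, take the two-spin system
\[
\lambda(1)=1,\quad\lambda(0)=q-1,\quad A(1,1)=1+y,\quad A(0,0)=1+\tfrac y{q-1},\quad A(0,1)=1.
\]
It is monotone; let $Z_2$ be its partition function. Given a sample $x$, put each edge $ab$ into $F$ independently with probability $1-1/A(x_a,x_b)$. The law $\nu$ of $F$ satisfies
\[
Z_2\,\nu(F)=y^{|F|}\prod_{K}\big(1+(q-1)^{|V(K)|-|E(K)|}\big),
\]
where $K$ ranges over the components of $(V,F)$. A tree contributes $q$, and any other component contributes a factor in $[1,2]$. Thus $Z\pi(F)=Z_2\nu(F)H(F)$ for an explicit $H(F)\in[1,q^{\cyc(F)}]$.

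By Lemma~\ref{lem:cyc} and Markov's inequality, there is $\ell=O(\log n)$ such that whp $\pi(\cyc>\ell)\le n^{-a-1}$. Accept $F$ with probability $q^{-\ell}H(F)\one_{\cyc(F)\le\ell}$. The accepted law is $\pi(\cdot\mid\cyc\le\ell)$, and the acceptance probability is $q^{-\ell}\pi(\cyc\le\ell)Z/Z_2\ge n^{-O(1)}$. So Theorem~\ref{thm:main}, with a larger $a$, gives both the sampler and the estimate.
\end{proof}

\section{Weak Poincar\'e inequality within a slice}\label{sec:mix}

We prove Proposition~\ref{prop:mix}. An event is \emph{likely} if it fails with probability $O(\e^{-10L})$, and \emph{unlikely} if its complement is likely. Constants are taken large enough to absorb union bounds over $n^{O(1)}$ events, and $\kappa$ is chosen last. Note that $L^{O(1)}=n^{o(1)}$.

\subsection{Disagreement clusters}

Draw $G$ from the ensemble, draw $x,x'$ independently from $\mu_M$, and give each edge an independent mark $T_e\sim\mathrm{Exp}(1)$. Call this law $\Pb_M$. Let $\Pb$ be the same law with the Gibbs distribution in place of $\mu_M$. Probabilities refer to $\Pb_M$ unless stated otherwise.

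Put $\sigma_v=\operatorname{sign}(x_v-x'_v)$, $g_v=|x_v-x'_v|$ and $Y_B=\sum_{v\in B}g_v\sigma_v$. An edge $ab$ is \emph{aligned} if $\sigma_a=\sigma_b\ne0$. Let $\mathcal O$ consist of $G$ and the unordered pairs $\{x_v,x'_v\}$. Given $\mathcal O$, the signs on the disagreeing vertices have weight
\[
\prod_e\exp(J_e\one_{e\text{ aligned}})\cdot\Pi(\sigma),\qquad \Pi(\sigma)=\exp\Big(-\tfrac12\sum_e\big(Y_{B(e)}/|B(e)|\big)^2\Big).
\]
The factor $\Pi$ is absent under $\Pb$. Here, for an edge between disagreeing vertices, $J_e$ is the logarithm of the ratio of the two sides of \eqref{eq:tp2}. It takes finitely many values, in an interval $[J_-,J_+]$ with $J_->0$.

For $t\ge0$, let
\[
F^t=\{e\text{ aligned}:\ T_e\le J_e-t\}.
\]
Its edges are \emph{open} and its components are \emph{clusters}. Conditioning on $F^t$ means revealing the labels and endpoints of its edges. Let $t\le J_-$. Given $\mathcal O$ and $F^t$, the signs are constant on clusters, and an edge outside $F^t$ contributes $\exp(t\one_{e\text{ aligned}})$, because $\e^{J_e}\Pr(T_e>J_e-t)=\e^t$.

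\begin{lemma}\label{lem:unif}
Under $\Pb$ or $\Pb_M$, condition on $x,x'$ and on any information about the edges other than $e$. Then the endpoints of $e$ take each value in $B(e)^2$ with probability $\Theta(n^{-2})$, and $T_e$ is an independent $\mathrm{Exp}(1)$ variable. The bound on the endpoints persists if we also condition on an event about $e$ that contains $\{T_e>J_+\}$.
\end{lemma}
\begin{proof}
Given $x,x'$, the graph has density proportional to $w_M(x)w_M(x')/Z_M^2$, or to $w(x)w(x')/Z^2$. Moving $e$ changes this by a factor $\Theta(1)$. Also $\Pr(T_e>J_+)=\Omega(1)$.
\end{proof}

In particular, given $x,x'$ and $F^t$, the edges outside $F^t$ can be revealed one at a time, each uniform up to constants. Except with probability $\e^{-\Omega(n)}$, each main block has $\Omega(n)$ edges with $T_e>J_+$, and these are never open. We assume this below.

\subsection{The clusters are small}

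An event \emph{forces imbalance} if, for some constant $b$, the $\Pb$-probability that it occurs while $|Y_B|\le n/L^b$ for all main blocks $B$ is at most $\exp(-n/L^b)$. The next lemma is the only place where the deficiency is used.

\begin{lemma}\label{lem:transfer}
An event that forces imbalance is unlikely under $\Pb_M$, provided that $\kappa\ge2b+1$.
\end{lemma}
\begin{proof}
By Azuma's inequality it is likely that $\log(Z/Z_M)\le2n/L^\kappa$. On this event,
\[
\frac{\mathrm d\Pb_M}{\mathrm d\Pb}\le(Z/Z_M)^2\,\Pi(\sigma)\le\exp\Big(\frac{4n}{L^\kappa}-\frac cn\sum_{B\text{ main}}Y_B^2\Big).
\]
Split according to whether some main block has $|Y_B|>n/L^b$.
\end{proof}

\begin{lemma}\label{lem:giant}
Let $\xi\ge L^{-O(1)}$ and $L^{-O(1)}\le t\le J_-$. There is $s=L^{O(1)}$ such that the event ``at least $\xi n$ vertices lie in $F^t$-clusters of size at least $s$'' forces imbalance.
\end{lemma}
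\begin{proof}
Work under $\Pb$. Put $s'=C/(t\xi^3)$ and $s=Cs'/\xi^2$, with $C$ large. Let $K$ be the union of the $F^t$-clusters of size at least $s$ and sign $+$. At the cost of a factor four, assume that $|K\cap B|\ge\xi n/4$ for a given main block $B$. Let $U$ be the union of the $F^0$-clusters of size at least $s'$ and sign $-$.

First reveal $x,x'$, and the edges of $F^0$ with their marks. This determines $K$ and $U$. By Lemma~\ref{lem:unif} and a Chernoff bound, except with probability $\e^{-c\xi^3n}$,
\begin{equation}\label{eq:KU}
|U\cap B|\ge\xi n/(8k)\quad\Longrightarrow\quad e(K,U)\ge c\,\xi^3n,
\end{equation}
where $e(\cdot,\cdot)$ counts edges between two sets.

Next, condition instead on $\mathcal O$ and $F^t$. Fix one of the at most $2^{n/s}$ candidates for $K$. Condition on $\sigma=+$ on $K$ and on the edges of $F^0$ that do not meet $K$. These edges split the disagreeing vertices outside $K$ into components. The components have independent signs, and a component $K'$ has odds $\exp(-t\,e(K,K'))$ of being negative. The set $U$ is the union of the negative components of size at least $s'$.

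A union bound over such unions shows that $e(K,U)\ge c\xi^3n$ has probability at most $2^{n/s'}\e^{-ct\xi^3n}$. The components of size less than $s'$ make independent contributions to $Y_B$ with nonnegative means. By Hoeffding's inequality, their total is below $-\xi n/16$ with probability at most $\exp(-c\xi^2n/s')$.

Outside these events, \eqref{eq:KU} gives $Y_B\ge\xi n/4-\xi n/8-\xi n/16=\xi n/16$. Summed over the candidates for $K$, the exceptional probability is at most $\e^{-n/s}$.
\end{proof}

\begin{lemma}\label{lem:small}
Fix $t_0\ge L^{-O(1)}$ with $t_0\le J_+$. It is likely that the clusters $K$ of $F^{t_0}$ satisfy $\sum_K|K|^2\le nL/t_0$ and $\max_K|K|\le L^8/t_0^2$.
\end{lemma}
\begin{proof}
We prove two likely implications for each $t\in[t_0,J_+]$.

\emph{Claim 1: if $\max|K|\le s_0:=L^{10}/t^2$, then $\sum|K|^2\le nL/t$.}
Suppose not, and condition on $x,x',F^t$. By pigeonhole there are a main block $B$, a number $\tau$, and $n'\ge n/s_0^2$ clusters of one nonzero sign, such that $|K\cap B|\in[\tau,2\tau)$ for each of them and
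\[
n'\tau^2\ge cnL/(t\log s_0).
\]
Put $t'=\min(t,J_-)/2$. Consider a split of these clusters into two parts, each with at least $n'/3$ clusters. Each edge of block $B$ outside $F^t$ joins the two parts and lies in $F^{t'}$ with conditional probability at least $ct(n'\tau/n)^2$. So the split is uncrossed with probability at most $\exp(-cn'L/\log s_0)$.

A union bound over the $2^{n'}$ splits shows that, with probability at least $1-\e^{-n'}$, $F^{t'}$ has a cluster of size at least $n'/3$. Such a cluster is unlikely by Lemmas~\ref{lem:transfer} and~\ref{lem:giant}.

\emph{Claim 2: if $\sum|K|^2\le\chi n$ with $\chi=L/t$, then $\max|K|\le L^6\chi^2$.}
Let $j=\lceil L\rceil$, and let $v_0,\dots,v_j$ lie in one cluster. Take a minimal open tree containing them, rooted at $v_0$. Call its marked vertices and its branch vertices special. For each special vertex other than the root, delete the top edge of the path that joins it to the nearest special vertex above.

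This deletes $h\le2j$ edges and leaves $h+1$ open paths. Each $v_i$, and each endpoint of a deleted edge, is an end of one of these paths.

Fix the labels of the deleted edges, in at most $m^h$ ways, and condition on $x,x'$ and all other edges. There are at most $(\chi n)^{h+1}$ choices for the ends of the paths. There are at most $(2h+2)^{j+1+2h}$ ways to assign the $v_i$ and the endpoints to these ends. The deleted edges fall in the assigned places with probability at most $(C/n^2)^h$. Therefore
\[
\E\Big[\sum_K|K|^{j+1};\ \sum_K|K|^2\le\chi n\Big]\le n\,(Cj^5\chi^2)^{j+1},
\]
and Markov's inequality proves Claim 2.

Now decrease $t$ from $J_+$, where $F^t$ is empty, to $t_0$ in steps of at most $1/n$. It is likely that at most $CL$ edges open in each step, so the largest cluster grows by a factor of at most $CL+1$. The bound $L^8/t^2$ at one step thus gives the hypothesis of Claim 1 at the next, and the two claims restore it.
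\end{proof}

\subsection{An Ising model on clusters}

Set
\[
u=L^{-200},\qquad u'=u^3,\qquad S=L^{12}u^{-2}.
\]
A cluster of $F^u$, and each of its vertices, is \emph{heavy} if it has size at least $u^{-1/2}$, and \emph{light} otherwise. The largest clusters have about $u^{-2}$ incident couplings of order $u$, which is slightly too many for a spectral bound. We will remove almost all of the coupling on edges with a light endpoint. The next lemma shows that few edges remain.

\begin{lemma}\label{lem:heavy}
It is likely that at most $nL^{-20}$ vertices are heavy.
\end{lemma}
\begin{proof}
A \emph{tripod} is an ordered triple of distinct bridges of $F^u$ with a common endpoint, each with at least $u^{-1/2}$ vertices on its far side. Contract all edges of $F^u$ except the bridges with at least $u^{-1/2}$ vertices on both sides. The resulting forest has at most $nu^{1/2}$ leaves, so its nodes of degree at least three have total degree at most $3nu^{1/2}$. Hence, if $G$ has maximum degree at most $2L$, there are at most $12L^2nu^{1/2}$ tripods.

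Put $\xi=L^{-20}$ and $j=\lceil L\rceil$. Fix a main block $B$ and a sign. Let $\mathcal A$ be the event that $B$ has at least $\xi n/4$ heavy vertices of that sign, that Lemma~\ref{lem:small} holds for $F^u$, and that all degrees are at most $L$.

Fix $3j$ distinct edge labels of block $B$. On $\mathcal A$, the graph without these edges still has $\xi n/8$ such vertices, in clusters of size $L^{O(1)}$. Given that graph and $x,x'$, the $3j$ edges form $j$ tripods on $4j$ distinct such clusters with probability at least $(c\xi^4/n^2)^j$, by Lemma~\ref{lem:unif}. Summing over the labels gives
\[
(c\,\xi^4n)^j\,\Pb_M(\mathcal A)\le(12L^2nu^{1/2})^j.
\]
So $\Pb_M(\mathcal A)\le(CL^{-18})^j$.
\end{proof}

Let $F_*$ consist of $F^u$ and the edges of $F^{u'}$ that have a light endpoint. The components of $F_*$ on the disagreeing vertices are called \emph{nodes}. Let $\Gamma$ be the multigraph on the nodes formed by the edges outside $F_*$ whose endpoints are heavy and lie in different nodes.

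Put $t_e=u$ if both endpoints of $e$ are heavy, and $t_e=u'$ otherwise. Given $\mathcal O$, the triple $(\sigma,F^u,F_*)$ has weight
\begin{equation}\label{eq:joint}
\prod_{e\in F^u}(\e^{J_e}-\e^u)\prod_{e\in F_*\setminus F^u}(\e^u-\e^{u'})\prod_{e\notin F_*}\exp(t_e\one_{e\text{ aligned}})\cdot\Pi(\sigma).
\end{equation}
The constraints are that edges of $F_*$ are aligned and that edges of $F_*\setminus F^u$ have a light endpoint. So, given $\D=(\mathcal O,F^u,F_*)$, the signs of the nodes form an Ising model without external field.

\begin{lemma}\label{lem:nodes}
The following are likely.
\begin{enumerate}[(a)]
\item $G$ has maximum degree at most $CL/\log L$.
\item Each node has at most $S$ vertices and spans at most $CL/\log n$ edges of $G$ beyond a spanning tree.
\item The number of ordered pairs of light vertices in a common node is at most $Cnu^{-1/2}$.
\item $\Gamma$ has degrees at most $Cu^{-2}L^{-8}$ and edge multiplicities at most $L$.
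\item For all but $n^{0.6}$ nodes, the ball of radius $\ell=\lceil\log^{1.2}L\rceil$ in $\Gamma$ is a tree.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is a binomial tail bound. Now condition on $x,x'$ and on $F^u$ satisfying Lemmas~\ref{lem:small} and~\ref{lem:heavy}. Each further edge lies in $F^{u'}$ and joins a given pair with conditional probability at most $Cu/n^2$. So $F_*\setminus F^u$ is dominated by a Poisson process of edges, with rate $Cu/n$ on each pair that is not heavy at both ends.

Explore this process as a branching process of $F^u$-clusters, and put $\theta=u^2L^{-10}$. We claim that the moment generating function at $\theta$ of the total size is at most $\e^{2\theta\tau}$ for a heavy root of size $\tau$, and at most $\e^{L^2\theta\tau}$ for a light root. This follows by induction on the number of generations. Indeed $\e^z-1\le2z$ on $[0,1]$, while $\sum|K|^2$ is at most $nu^{-1/2}$ over light clusters and at most $nL/u$ over heavy ones. The two exponents are therefore at most
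\[
\theta\tau(1+Cu^{1/2}L^2)\le2\theta\tau\qquad\text{and}\qquad\theta\tau(1+CL+Cu^{1/2}L^2)\le L^2\theta\tau .
\]
Since $\theta S=L^2$, the size bound in (b) follows.

For (c), sum over paths of clusters that start and end at light clusters and have no two consecutive heavy ones. The expected number of connected light pairs is at most
\[
nu^{-1/2}\sum_{i\ge0}\big(Cu^{1/2}(1+CL)\big)^i\le2nu^{-1/2}.
\]
If only components of size at most $S$ are counted, one edge changes the count by at most $2S^2$. The bounded-differences inequality for Poisson processes gives (c).

Each node lies in a cluster of $F^{u'}$, which has size $L^{O(1)}$ by Lemma~\ref{lem:small}. If such a cluster spans $j$ edges beyond an open spanning tree, it is still a cluster when these edges are removed. Summing over their labels, this has probability at most $n(L^{O(1)}/n)^j$. This completes (b).

Finally, condition also on $F_*$ and reveal the remaining edges using Lemma~\ref{lem:unif}. Each edge adds to the $\Gamma$-degree of a given node with probability at most $CSL^{-20}/n$, and joins two given nodes with probability at most $CS^2/n^2$. This gives (d).

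The second bound also shows that $\Gamma$ has $j$ edge-disjoint cycles of length at most $2\ell+1$ with probability at most $(L^{O(\ell)})^j/j!$. Note that $L^{O(\ell)}=n^{o(1)}$. So it is likely that a maximal family of such cycles has at most $\sqrt n$ members. Every node whose ball is not a tree is within distance $\ell$ of this family, and (e) follows from (d).
\end{proof}

\subsection{The spectral bound}

\begin{lemma}\label{lem:perron}
Fix $\eta\in(0,\frac1{10})$ and let $A_\Gamma$ be the adjacency matrix of $\Gamma$. It is likely that every unit vector $z\ge0$ with $\|z\|_\infty\le S^2/\sqrt n$ satisfies $\frac u2z^{\mathsf T}A_\Gamma z\le1+5\eta$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the event that Lemma~\ref{lem:nodes}(d,e) hold and some such $z$ violates the bound. It is determined by $\D$. We show that it forces imbalance, so we work under $\Pb$ given $\D$.

Reveal one at a time which edges of $\Gamma$ lie in $F^{u'}$. At each stage the signs form a ferromagnetic Ising model without field, so the next edge is aligned with probability at least $\frac12$, by Griffiths' inequality. Hence $F^{u'}$ dominates independent percolation on $\Gamma$ with parameter
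\[
p=\tfrac12(1-\e^{u'-u})=(1-o(1))\tfrac u2 .
\]

Let $y$ maximise $p\,y^{\mathsf T}A_\Gamma y-(1+3\eta)\|y\|^2$ over vectors with entries in $[0,1]$. Testing $z/\|z\|_\infty$ shows that the maximum is at least $\eta n/S^4$. By optimality, $p(A_\Gamma y)_a\ge(1+3\eta)y_a$ for every node $a$, with equality when $0<y_a<1$. So only nodes with $y_a=1$ contribute to the maximum, and each contributes at most $S$. There are thus at least $\eta n/S^5$ of them.

Take such a node whose ball is a tree. For adjacent nodes $a,b$ in the ball, put $\psi_{ab}=(y_a-2py_b)_+$. Since $p^2\deg_\Gamma(a)=o(1)$ by (d), interior nodes $a$ satisfy
\[
\sum_{a'\sim a,\ a'\ne b}p\,\psi_{a'a}\ \ge\ \big((1+3\eta-o(1))y_a-py_b\big)_+\ \ge\ (1+2\eta)\psi_{ab}.
\]
The same holds at the centre, with no excluded neighbour and with $y_a$ in place of $\psi_{ab}$.

Let $s=L^{O(1)}$, and mark each node independently with probability $h_0=\eta/(2s)$. Put $h_{i+1}=\min(\eta,(1+\eta)h_i)$. By induction, $a$ is joined to a marked node within $i$ steps, avoiding $b$, with probability at least $h_i\psi_{ab}$. The inductive step is
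\[
1-\exp\big(-(1+2\eta)h_i\psi_{ab}\big)\ge(1+\eta)h_i\psi_{ab}.
\]
We reach $h_i=\eta$ at some $i=O(\log L)<\ell$. So the centre is joined to a marked node with probability at least $\eta$, and its percolation cluster has at least $s$ nodes with probability at least $\eta/2$.

The number of nodes in such clusters changes by at most $2s$ when one edge changes. Hence it is at least $\xi n$, where $\xi=\eta^2/(4S^5)$, except with probability $\exp(-n/L^{O(1)})$. The value of $\xi$ does not depend on $s$, so we may take $s$ from Lemma~\ref{lem:giant} with $t=u'$. Thus $\mathcal B$ forces imbalance, and Lemma~\ref{lem:transfer} applies.
\end{proof}

We also need a criterion that involves only the top eigenvalue. It is in the spirit of \cite{BCDP,AJKPV} and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:bochner}
For every $c_0\in(0,1)$ there is $\eta_0>0$ such that the following holds. Let $W$ be symmetric with zero diagonal, $\lambda_{\max}(W)\le1-c_0$ and $\max_a\sum_bW_{ab}^2\le\eta_0$. Then the distribution on $\pm1$ vectors proportional to $\exp(\frac12\sigma^{\mathsf T}W\sigma)$ satisfies $\Var f\le\frac2{c_0}\sum_a\E\Var_af$.
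\end{lemma}

\begin{lemma}\label{lem:gap}
It is likely that $\D$ is such that all functions $\varphi$ of the node signs satisfy
\begin{equation}\label{eq:gap}
\Var(\varphi\mid\D)\le C\sum_a\E\big[(\varphi(\sigma)-\varphi(\sigma^a))^2\mid\D\big],
\end{equation}
where $\sigma^a$ is $\sigma$ with node $a$ flipped.
\end{lemma}
\begin{proof}
By \eqref{eq:joint}, the interaction matrix is the off-diagonal part of $X+X'-R$, defined as follows.
\begin{itemize}
\item $X=\sum_{e\notin F_*}X_e$. If $e$ has heavy endpoints in nodes $a$ and $b$, then $X_e=\frac u2(\one_a\one_b^{\mathsf T}+\one_b\one_a^{\mathsf T})$. Otherwise $X_e=0$.
\item $X'$ collects the couplings $u'/2$ in the same way.
\item $R=\sum_er_er_e^{\mathsf T}$, where $r_e(a)=|B(e)|^{-1}\sum_{v\in a\cap B(e)}g_v$.
\end{itemize}
By Lemma~\ref{lem:nodes}, $\|X'\|\le u'LS=o(1)$, and the entries of $R$ are $O(S^2/n)$. All diagonal entries are $o(1)$, and each row of $X$ has squared norm $O(L^{-7})$. By Lemma~\ref{lem:bochner}, it suffices to show that $\lambda_{\max}(X-R)\le1-c$.

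Condition on $x,x',F^u,F_*$, reveal the other edges in order, and put
\[
Q=\sum_{e\notin F_*}\E[X_e\mid\text{earlier edges}].
\]
The matrix $Q$ depends on the signs, but it serves only to certify a property of $\D$. The martingale $X-Q$ has increments of norm $O(u)$. Its predictable quadratic variation has norm $O(u^2SL^{-20})=O(L^{-8})$, because each $X_e^2$ is diagonal.

The matrix Freedman inequality \cite{Tropp} states that a symmetric matrix martingale of dimension at most $n$, with increments of norm at most $b$ and predictable quadratic variation of norm at most $v$, has norm at least $t$ with probability at most $2n\exp(-t^2/(2v+2bt/3))$. So it is likely that $\|X-Q\|=o(1)$.

Define $p_e$ like $r_e$, but summing over heavy vertices only, and let $Q_0=u\sum_{e\notin F_*}p_ep_e^{\mathsf T}$. By Lemma~\ref{lem:unif} there are constants $0<c_1<C_1$ with
\[
c_1Q_0\le Q\le C_1Q_0\quad\text{entrywise}.
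\]
Let $\rho$ be the Perron eigenvalue of $Q$. The entries of $Q$ are $O(uS^2/n)$, so if $\rho\ge1$, the unit Perron vector has entries at most $S^2/\sqrt n$. Lemma~\ref{lem:perron} therefore gives $\rho\le1+5\eta+o(1)$. Since $0\le Q-c_1Q_0\le(1-c_1/C_1)Q$ entrywise,
\[
\lambda_{\max}(Q-c_1Q_0)\le(1-c_1/C_1)(1+5\eta+o(1)).
\]
This is at most $1-c$ when $\eta$ is small.

It remains to compare $R$ with $c_1Q_0$. For every vector $z$ we have $(r_e\cdot z)^2\ge\frac12(p_e\cdot z)^2-((r_e-p_e)\cdot z)^2$. By Lemma~\ref{lem:nodes}(c), $\sum_e\|r_e-p_e\|^2=O(u^{-1/2})$. Hence
\[
R\ \succeq\ 2c_1u\sum_{e\notin F_*}r_er_e^{\mathsf T}\ \succeq\ c_1Q_0-O(u^{1/2})I.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mix}}

Call $\D$ \emph{regular} if it satisfies Lemma~\ref{lem:nodes} and \eqref{eq:gap}. By Markov's inequality, with probability at least $1-\e^{-4L}$ the graph $G$ is such that $\D$ is regular with conditional probability at least $1-\e^{-5L}$. Fix such a graph.

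For a function $f$, put $\varphi=f(x)-f(x')$. It is odd in $\sigma$, so $\E[\varphi\mid\D]=0$. Hence
\begin{equation}\label{eq:var}
2\Var_{\mu_M}f=\E\varphi^2\le C\,\E\Big[\one_{\rm regular}\sum_a(\varphi(\sigma)-\varphi(\sigma^a))^2\Big]+4\e^{-5L}\|f\|_\infty^2 .
\end{equation}
For $f=\sum f_i$ as in part (2), a node meets at most $2S$ of the $f_i$, and each $f_i$ meets at most two nodes. Part (2) follows from \eqref{eq:var} by Cauchy--Schwarz.

For part (1) we flip each node one vertex at a time.

\emph{The order.} Fix a rooted spanning tree of $a$ in $F_*$, depending only on $\D$. Flip the vertices in depth-first preorder, always visiting the largest child subtree last. The flipped set $U$ is always connected, and at most $1+\log_2S=O(\log L)$ of its vertices have an unflipped tree neighbour. By Lemma~\ref{lem:nodes}(a,b), at most $CL$ edges of $F_*$ join $U$ to $a\setminus U$. Call these the \emph{cut edges}.

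Map the state $\omega=(x,x',F^u,F_*)$ to the state $\omega'$ in which $U$ is flipped and the cut edges are removed from $F^u$ and $F_*$. Light vertices stay light, so $\omega'$ satisfies the constraints of \eqref{eq:joint}.

\emph{The weights.} We claim that the weight of $\omega$ is at most $\e^{CL}$ times that of $\omega'$, for all $a$ and $U$, except on an event of probability $O(\e^{-10L})$. There are four changes in \eqref{eq:joint}.
\begin{itemize}
\item The cut edges and the other edges inside $a$ that change alignment number $O(L)$, and each costs a constant factor.
\item Each cut edge makes at most $2u^{-1/2}$ vertices light. The resulting changes in the $t_e$ cost $\exp(O(L\cdot u^{-1/2}\cdot L\cdot u))=O(1)$.
\item The edges from $U$ to other nodes change the log-weight by $\pm\sum_b\alpha_b\sigma_b$. The coefficients are determined by $\D$ and $U$, and $\sum_b\alpha_b^2=o(1)$ by Lemma~\ref{lem:nodes}(a,b,d).
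\item $\log\Pi$ changes by $O(S(S+\max_B|Y_B|)/n)$. Each $Y_B$ is linear in the node signs, with coefficient vector of norm $O(\sqrt{nS})$.
\end{itemize}
Let $\Phi$ be a linear function of the signs whose coefficient vector has norm at most one. Applying \eqref{eq:gap} to $\e^{\theta\Phi/2}$ gives $(1-C\theta^2)\E\e^{\theta\Phi}\le(\E\e^{\theta\Phi/2})^2$ for small $|\theta|$. Since $\E\Phi=0$, iterating gives $\E\e^{c|\Phi|}=O(1)$. So it is likely that each of the $O(n)$ linear functions above is at most $CL$ times the norm of its coefficient vector. This proves the claim.

\emph{The preimages.} Suppose that we are given $\omega'$ and the last flipped vertex. Then $U$ is the $F_*$-component of that vertex in $\omega'$. To recover $\omega$, it suffices to list the cut edges and to say which of them were in $F^u$.

The tree edges are specified by $O(\log L)$ vertices of $U$ and a labelling of their incident edges. This gives $S^{O(\log L)}3^{CL}=\e^{O(L)}$ choices. The other cut edges give $(3m)^{CL/\log n}=\e^{O(L)}$ choices.

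Apply Cauchy--Schwarz along the flips and sum over $\omega'$. The first term on the right of \eqref{eq:var} is then at most
\[
\e^{CL}\sum_v\sum_{s=0}^k\E_{\mu_M}\big(f(x)-f(x^{v\leftarrow s})\big)^2+O(n\e^{-10L})\|f\|_\infty^2 ,
\]
where $x^{v\leftarrow s}$ is $x$ with the spin at $v$ set to $s$. All single-site conditional probabilities are at least $\e^{-CL}$, by the degree bound. So the double sum is at most $\e^{CL}\mathcal E(f)$, and part (1) follows.\qed

\section{Stability of the deficiency and proof of Proposition~\ref{prop:halve}}\label{sec:halve}

It suffices to treat part (2) of the halving path. We show that $\E\log Z$ and $\E\log Z_M$ each change by at most $n^{1-c}$.

Consider a step that moves $e$ from block $V$ to $V_1$ or $V_2$. Remove $e$ together with its penalty term. Let $\langle\cdot\rangle$ denote expectation in the remaining model, and let $p_v$ be the marginal at $v$. Reinserting $e$ in block $B$ adds
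\begin{equation}\label{eq:insert}
\E\log\big\langle A(x_a,x_b)\,\e^{-(\bar x_B-M)^2}\big\rangle,\qquad a,b\text{ uniform in }B,
\end{equation}
to $\E\log Z_M$. The same holds for $\E\log Z$ without the exponential factor. We must show that \eqref{eq:insert} depends on $B$ only through an error $n^{-c}$.

Suppose that the average covariance between two spins, and the variance of $\bar x_B$, are at most $n^{-c}$. Then, up to an error $n^{-c}$, \eqref{eq:insert} equals
\begin{equation}\label{eq:product}
\E\big[\log(p_a^{\mathsf T}Ap_b)-(\langle\bar x_B\rangle-M)^2\big].
\end{equation}
Call $\phi$ a \emph{test function} if $\phi(p)=\sum_ss\,p(s)$, or if $\phi(p)=\log(p^{\mathsf T}Ap')$ for a probability vector $p'$. Put $\Psi_i=\sum_{v\in V_i}\phi(p_v)$. It is enough to prove that
\begin{equation}\label{eq:halves}
\E|\Psi_1-\Psi_2|=O(n^{0.9})\qquad\text{for each test function.}
\end{equation}
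Indeed, summing \eqref{eq:halves} over an $n^{-c}$-net of vectors $p'$, with $c$ small, gives $\E\sup_\phi|\Psi_1-\Psi_2|=O(n^{1-c})$. Then \eqref{eq:product} is the same for $V$, $V_1$ and $V_2$ up to $O(n^{-c})$.

Note that the ensemble is symmetric in $V_1$ and $V_2$ after removing at most one more edge. So \eqref{eq:halves} follows once $\Psi_i$ is concentrated and insensitive to that removal.

\paragraph{The unrestrained model.}
Let $\Sigma=\sum_vx_v$, and multiply the weights by $\e^{h\Sigma}$, with $h$ uniform in $[0,n^{-0.1}]$. This changes $\log Z$ by $O(n^{0.9})$, so we may average over $h$ throughout.

By \eqref{eq:tp2} the FKG inequality holds. Hence the covariance of bounded functions of $x_a$ and of $x_b$ is at most $C\Cov(x_a,x_b)$ in absolute value. Moreover $\int\Var\Sigma\,\mathrm dh\le kn$. So the average covariance is $O(n^{-0.9})$.

Next consider adding an edge $ab$. For large $C$, the function $A(x_a,x_b)\e^{C(x_a+x_b)}$ is increasing and $A(x_a,x_b)\e^{-C(x_a+x_b)}$ is decreasing. By FKG, the old and new distributions both lie stochastically between the tilts of the old one by $\e^{\mp C(x_a+x_b)}$. The total change in the marginals is therefore at most a constant times
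\[
\int_{-C}^{C}\Cov_{y}(\Sigma,x_a+x_b)\,\mathrm dy,
\]
where $y$ is the strength of the tilt. The integrand is the $h$-derivative of $\langle x_a+x_b\rangle_y$, so the integral of this expression over $h$ is $O(1)$.

Split the range of $h$ into $\lceil n^{0.1}\rceil$ equal intervals. By the last bound, the average of $\Psi_i$ over one interval changes by $O(n^{0.2})$ when an edge is added or moved. So it has standard deviation $O(n^{0.7})$, and its means for $i=1,2$ differ by $O(n^{0.2})$.

Each $p_v$ is stochastically increasing in $h$, so $\Psi_i$ has total variation $O(n)$. On average over $h$, it therefore differs from its interval average by $O(n^{0.9})$. This proves \eqref{eq:halves}.

\paragraph{The restrained model.}
By induction along the path, the current deficiency is at most $(\log n)^{-2\kappa}+n^{-c}\le(\log n)^{-\kappa}$. So Proposition~\ref{prop:mix}(2) applies with $L=\log n$, and it fails with probability at most $n^{-4}$. It continues to hold, with a bound $\Theta=O(L^\kappa)$, after any bounded reweighting, and in particular after removing a bounded number of edges and penalty terms. The failure event contributes $o(1)$ to the estimates below.

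The covariance matrix of the indicators $\one_{x_v=s}$ then has operator norm $O(\Theta)$. This gives the required bounds on the average covariance and on the variance of $\bar x_B$. It also shows that a bounded reweighting changes the marginals by vectors $\Delta_v$ with $\sum_v\|\Delta_v\|^2=O(\Theta)$. Such a reweighting changes $\Psi_i$ by $O(\sqrt{n\Theta})$, so
\[
|\E\Psi_1-\E\Psi_2|=O(\sqrt{n\Theta}).
\]

For concentration, remove another edge and reinsert it at uniform endpoints $a,b$ in its block. Test functions have bounded first and second derivatives, so $\Psi_i$ changes by
\[
\frac{\Cov\big(f,A(x_a,x_b)\big)}{\langle A(x_a,x_b)\rangle}+O(\Theta),\qquad f=\sum_{v\in V_i}\sum_s\partial_s\phi(p_v)\one_{x_v=s}.
\]
All quantities here refer to the model without that edge, and $\Var f=O(n\Theta)$.

Partition the pairs $(a,b)$ according to the cyclic difference $b-a$ in the block. Each vertex occurs at most twice in each class. By Proposition~\ref{prop:mix}(2) and duality, within a class,
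\[
\sum_{(a,b)}\Cov\big(f,A(x_a,x_b)\big)^2\le C\Theta\Var f=O(n\Theta^2).
\]
So the mean square change in $\Psi_i$ is $O(\Theta^2)$. The Efron--Stein inequality gives $\Var\Psi_i=O(n\Theta^2)$, and \eqref{eq:halves} follows.

Summing over the $m$ steps completes the induction and the proof.\qed

\appendix
\section{Remaining proofs for Theorems~\ref{thm:rc} and~\ref{thm:main}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ais}]
We may assume that $\gamma=(\epsilon/T)^{30}$. The Glauber operator $\mathsf P$ is positive semidefinite and contracts $\|\cdot\|_\infty$. So $\mathrm{WPI}(\Lambda,\gamma)$ gives
\begin{equation}\label{eq:warm}
\Var(\mathsf P^tf)\le(\e^{-t/\Lambda}+\gamma)\|f\|_\infty^2 .
\end{equation}
The subdivided weights satisfy $\mathrm{WPI}(C\Lambda,C\gamma)$; use $C\Lambda\log(1/\gamma)$ steps for each. By \eqref{eq:warm}, a measure of bounded density is then taken to within $O(\sqrt\gamma)$ of the appropriate multiple of the target.

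By induction, each $X_l$ is within $O(TP\sqrt\gamma)$ of its target. Let $\zeta_l=\log(\tilde w_{l+1}/\tilde w_l)$, so that $|\zeta_l|=O(1/P)$. The same induction, applied to the law of $X_l$ weighted by $\zeta_l$, shows that distinct terms $\zeta_l(X_l)$ have covariance $O(T\sqrt\gamma/P)$.

Under its target, the mean of $\zeta_l$ is the logarithm of the ratio of consecutive normalising sums, up to $O(P^{-2})$. Hence $\log W$ has bias and variance $O(T/P+T^3P\sqrt\gamma)$. Take $P=\lceil(T/\epsilon)^4\rceil$ and apply Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cyc}]
The number $\cyc(F)$ is the number of components of the 2-core of $(V,F)$. In the joint law of $(G,F)$, condition on all edges outside this core, on their states, and on the core degree of each vertex. The core is then a uniform pairing of half-edges, reweighted by $q^{c(F)}/Z$.

Switching two pairs changes this weight by a factor $\Theta(1)$. So, given any partial pairing, the partner of a half-edge is uniform among the remaining half-edges, up to a constant factor.

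Expose the pairing one component at a time. All core degrees are at least two, so a component is completed only when its last two unpaired half-edges are paired with each other. When $j$ pairs remain, this has conditional probability at most $C/j$. Therefore $\E2^{\cyc(F)}\le\prod_{j\le m}(1+C/j)\le n^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
Let $D_af=f-\E[f\mid\sigma_{-a}]$, and let $v_a\le1$ be the conditional variance of $\sigma_a$. Put
\[
G_a=\tfrac12\sqrt{v_a}\,\big(f|_{\sigma_a=1}-f|_{\sigma_a=-1}\big),\qquad z_a=\sqrt{v_a}\,G_a .
\]
Then $\E G_a^2=\E(D_af)^2=\E\Var_af$.

Fix $a\ne b$, condition on all other signs, and write $\omega=W_{ab}$, so that $|\omega|\le\sqrt{\eta_0}$. Let $\bar v_a,\bar v_b$ be the variances of $\sigma_a,\sigma_b$, let $\xi_a,\xi_b$ be these signs standardised, and let $\rho=\E\xi_a\xi_b$. Uniformly in the conditioning,
\[
v_a=(1+O(\omega))\bar v_a,\qquad v_b=(1+O(\omega))\bar v_b,\qquad\rho=\omega\sqrt{\bar v_a\bar v_b}+O(\omega^2).
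\]
Write $f=\E f+\alpha\xi_a+\beta\xi_b+f_\perp$, where $f_\perp$ is orthogonal to all functions of one sign. Then $D_af=\alpha(\xi_a-\rho\xi_b)+f_\perp$, and similarly for $b$. So
\[
\E[D_af\,D_bf]=-\alpha\beta\rho(1-\rho^2)+\|f_\perp\|^2,\qquad\E G_a^2=\alpha^2(1-\rho^2)+\|f_\perp\|^2 .
\]
Moreover $\|G_a-\alpha\|\le C|\omega\alpha|+\|f_\perp\|$, and similarly for $G_b$. Consequently
\[
\omega\,\E z_az_b=\omega\sqrt{\bar v_a\bar v_b}\,\alpha\beta+O\Big(\omega^2(\alpha^2+\beta^2)+|\omega|(|\alpha|+|\beta|)\|f_\perp\|+|\omega|\,\|f_\perp\|^2\Big).
\]
For small $\eta_0$, the term $\|f_\perp\|^2$ absorbs the errors that involve $f_\perp$, by the AM--GM inequality. This leaves
\[
\E[D_af\,D_bf]\ge-\omega\,\E z_az_b-C\omega^2\,\E(G_a^2+G_b^2),
\]
with an absolute constant $C$. Remove the conditioning and sum over $a\ne b$. Since $z^{\mathsf T}Wz\le(1-c_0)\sum_aG_a^2$, we obtain
\[
\E\Big(\sum_aD_af\Big)^2\ge(c_0-2C\eta_0)\sum_a\E(D_af)^2 .
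\]
So every nonzero eigenvalue of $\sum_aD_a$ is at least $c_0/2$ when $\eta_0$ is small.
\end{proof}

\end{document}
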